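\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\theoremstyle{definition}
\newtheorem{rem}{REMARK}
\newtheorem{ex}{EXAMPLE}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sV}{{\mathsf V}}
\newcommand{\sr}{{\mathsf r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{{\rm HS}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\begin{document}
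\title[Dynamics of jellium in the thermodynamic limit]
{A correlation estimate from relative entropy\\ and the dynamics of jellium\\
in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a bound on a Wick ordered fermionic operator in terms of the
number of excitations implies the same bound, up to a constant, in terms of the
relative entropy. We apply this to the time evolution of jellium at high density
and positive temperature, with Coulomb or Yukawa interaction, when the
thermodynamic limit is taken first. The gas follows the Vlasov--Poisson equation
as long as the classical solution is smooth, and we identify the first
correction, which contains the exchange term. The error bounds are uniform in the
volume and in the screening parameter. Exact Gibbs states of the interacting gas
are admissible initial data.
\end{abstract}

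\maketitle

\section{Introduction}

Rigorous work on the exchange energy of the electron gas rests on two tools. The
first is a decomposition of the interaction into length scales. It goes back to
Fefferman and de la Llave \cite{FL} and was extended to general radial functions
by Hainzl and Seiringer \cite{HS}. With Gaussians in place of balls, as in
\cite{PRSS}, it reads
\begin{equation}\label{dec}
\frac{e^{-\mu|x|}}{|x|}=\int_0^\infty\frac{dr}r\,V_r(x)\ ,\qquad
V_r(x)=\sqrt{\frac2\pi}\,\frac{e^{-\mu^2r^2/2}}{r}\,e^{-|x|^2/2r^2}
\end{equation}
for $x\in\R^3$ and $\mu\geq0$. The second tool is a correlation estimate
\cite{B,GS}, which bounds the error of the Hartree--Fock approximation on each
scale by the number of particles outside a Slater determinant. Together they give
the ground state energy of jellium at high density, including the exchange term,
for $\mu=0$ in \cite{GS} and for $\mu>0$ in \cite{HS}. The free energy was
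treated by Seiringer \cite{S}. In each case the volume goes to infinity before
the density does.

Our aim is the corresponding theorem for the time evolution. At density $\rho$,
the ratio of the Fermi wavelength to the Thomas--Fermi screening length is a
small parameter $\hbar\sim\rho^{-1/6}$. Take the gas at a temperature comparable
to the Fermi temperature, and disturb it periodically on the scale of the
screening length, with arbitrary amplitude. Theorem~\ref{jel} below shows that
its Wigner function follows the Vlasov--Poisson equation, and determines the
correction of order $\hbar^2$. This correction is generated by the exchange
potential, which has long been used in plasma physics \cite{RZ}, and by the
Wigner--Moyal term. It has the same relative size as the exchange energy in
\cite{GS,HS}. The remainder is $O(\hbar^{2+\delta})$, uniformly in the volume and
in $\mu$. The interaction is not cut off at short or at long distances.

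Most earlier derivations concern $N\sim\hbar^{-3}$ particles in a volume of order
one. For regular potentials, the Vlasov equation was obtained in \cite{NS,Sp} and
the Hartree--Fock equation in \cite{EESY,BPS,BJPSS}. For the Coulomb potential,
the result of \cite{PRSS} assumes an unproved bound on the Hartree--Fock
solution, and that of \cite{CLS} needs a cutoff or times of order $\hbar^{1/2}$.
Bounds uniform in the volume were found by Fresta, Porta and Schlein
\cite{FPS1,FPS2}. They require a smooth, rapidly decaying potential and, for
non-relativistic particles, short times. None of these results distinguishes the
Hartree--Fock from the Hartree evolution. We know of no earlier derivation of a
nonlinear evolution equation for the quantum Coulomb gas in the thermodynamic
limit, even to leading order.

In a large volume the total number of excitations is itself large, so its higher
moments are of little use, and the Coulomb force is not integrable at infinity.
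We therefore work with one extensive quantity, the relative entropy plus the
electrostatic energy of the fluctuations. This follows the relative entropy
method \cite{Y,NY} and the modulated free energy of \cite{BJW}. What is needed to
close the argument is a correlation estimate of the right order in the relative
entropy. It is given in Theorem~\ref{corr} in Section~\ref{s2}, and holds for any
quasi-free reference state. Section~\ref{s3} contains the result on jellium and
Section~\ref{s4} its proof.

\section{The Correlation Estimate}\label{s2}

Let $\hh$ be a one-particle Hilbert space. A \emph{state} is a density matrix
$\Gamma$ on the fermionic Fock space over $\hh$ that commutes with the particle
number $\hat n$. Its one-particle density matrix is denoted by $\gamma$. For a
self-adjoint $A$ with $\Tr e^{-A}<\infty$, put
\[
\Gamma_A=Z^{-1}e^{-\dG(A)}\ ,\qquad \omega=(1+e^A)^{-1}\ ,\qquad
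S(\Gamma|\Gamma_A)=\Tr\Gamma(\log\Gamma-\log\Gamma_A)\ .
\]
Colons denote Wick ordering with respect to $\Gamma_A$. For operators $B$ on
$\hh$ and $G$ on $\hh\otimes\hh$ we write
\[
J(B)=\sum B_{ij}\wick{a_i^*a_j}=\dG(B)-\Tr B\omega\ ,\qquad
Q(G)=\sum G_{ij,kl}\wick{a_i^*a_j^*a_la_k}\ .
\]
Wick ordered $m$-body operators are defined in the same way. If
$\Tr\Gamma\hat n^m<\infty$, their expectation in $\Gamma$ is the trace of their
kernel against a trace class operator. By Wick's theorem,
\begin{multline}\label{contr}
J(B)J(B')=Q(B\otimes B')+J\big(B(1-\omega)B'-B'\omega B\big)\\
+\Tr\omega B(1-\omega)B'\ .
\end{multline}

Choose a basis of eigenvectors of $\omega$, with eigenvalues $v_j^2$, and let
$u_j^2=1-v_j^2$, $v=\omega^{1/2}$. In the Araki--Wyss representation \cite{AW},
$a_j=u_jc_j+v_jd_j^*$ acts on the Fock space of two families $c_j,d_j$ of
annihilation operators. The vacuum represents $\Gamma_A$, and Wick ordering
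becomes normal ordering. The number of excitations is
$\cN=\sum_j(c_j^*c_j+d_j^*d_j)$. Below, $\Psi$ is always a unit vector in this
space that involves only finitely many modes, and
$N_\Psi=\langle\Psi,\cN\Psi\rangle$.

\begin{thm}[{\bf Correlation Estimate}]\label{corr}
Let $Q$ be a Wick ordered $m$-body operator with bounded kernel. Suppose that
$\re\langle\Psi,Q\Psi\rangle\leq\phi(N_\Psi)$ for all $\Psi$, where $\phi\geq0$
is nondecreasing. Then every state with $\Tr\Gamma\hat n^m<\infty$ and finite
relative entropy satisfies
\begin{equation}
\re\Tr\Gamma Q\leq e^m\,\phi\big(\tfrac12S(\Gamma|\Gamma_A)\big)\ .
\end{equation}
\end{thm}

\begin{proof}
Restrict both states to the first $n$ modes and compress the kernel of $Q$ to
these modes. The relative entropy does not increase, and the expectation of $Q$
converges to $\Tr\Gamma Q$ as $n\to\infty$. The compression does not change
$\langle\Psi,Q\Psi\rangle$ if $\Psi$ involves only these modes. Hence we may take
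$\dim\hh<\infty$. Passing to $(1-\eps)\Gamma+\eps\Gamma_A$, we may also assume
$\Gamma\geq\eps\Gamma_A$.

Let $\Gamma(s)$ be the solution, with $\Gamma(0)=\Gamma$, of
\begin{multline*}
\partial_s\Gamma=\sum_j\Big[u_j^2\big(a_j\Gamma a_j^*
-\tfrac12a_j^*a_j\Gamma-\tfrac12\Gamma a_j^*a_j\big)\\
+v_j^2\big(a_j^*\Gamma a_j-\tfrac12a_ja_j^*\Gamma-\tfrac12\Gamma a_ja_j^*\big)\Big]\ .
\end{multline*}
This flow preserves positivity and fixes $\Gamma_A$, so $\Gamma(s)$ is
invertible. Up to a sign, a Wick monomial is a product of factors $a_j$, $a_j^*$
and $a_j^*a_j-v_j^2$ with distinct $j$. If its degree is even, the $j$'th term of
the dual generator multiplies it by $-\frac12$ in the first two cases, by $-1$ in
the third, and by $0$ if the mode $j$ does not occur. Therefore
\begin{equation}\label{decay}
\Tr\Gamma(s)Q=e^{-ms}\Tr\Gamma Q\ .
\end{equation}
Let $\lambda_\alpha$ and $|\alpha\rangle$ be the eigenvalues and eigenvectors of
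$\Gamma(s)$. Using $(x-y)\log(x/y)\geq4(\sqrt x-\sqrt y)^2$, we find
\begin{align*}
-\frac d{ds}S(\Gamma(s)|\Gamma_A)
&=\sum_{j,\alpha,\alpha'}|\langle\alpha'|a_j|\alpha\rangle|^2
\big(u_j^2\lambda_\alpha-v_j^2\lambda_{\alpha'}\big)
\log\frac{u_j^2\lambda_\alpha}{v_j^2\lambda_{\alpha'}}\\
&\geq4\sum_j\big\|u_ja_j\Gamma(s)^{1/2}-v_j\Gamma(s)^{1/2}a_j\big\|_\HS^2\ .
\end{align*}
So there is an $s\in[0,1]$ for which the last sum is at most
$\frac14S(\Gamma|\Gamma_A)$.

On the space of Hilbert--Schmidt operators, let $a_j$ act by left multiplication
and put $\tilde a_jX=(-1)^{\hat n}X(-1)^{\hat n}a_j$. The $a_j$ and $\tilde a_j$
together satisfy the canonical anticommutation relations. So do
$c_j=u_ja_j-v_j\tilde a_j$ and $d_j=v_ja_j^*+u_j\tilde a_j^*$, and these
annihilate $\Gamma_A^{1/2}$. Counting dimensions, we see that this is the
Araki--Wyss representation. For $\Psi=\Gamma(s)^{1/2}$ we have
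$c_j\Psi=u_ja_j\Psi-v_j\Psi a_j$ and $d_j\Psi=-(c_j\Psi)^*$. Thus
$N_\Psi\leq\frac12S(\Gamma|\Gamma_A)$, and the claim follows from (\ref{decay}).
\end{proof}

\begin{rem}
The flow is the fermionic Ornstein--Uhlenbeck semigroup, and the lower bound on
its entropy production is known, see \cite{KT,CM}. The point here is to combine
it with (\ref{decay}). The vector $\Gamma^{1/2}$ itself may have many
excitations, but a smoothed version has few, and has the same Wick moments up to
a factor.
\end{rem}

To apply the theorem, write $a(e)=c(e)+d(e)^*$ for $e\in\hh$, where
$c(e)=\sum\bar e_ju_jc_j$ and $d(e)=\sum e_jv_jd_j$. Then $\|c(e)\|\leq\|e\|$,
$\|d(e)\|=\|ve\|$, and
\begin{equation}\label{four}
\wick{a^*(e)a(e')}=c(e)^*c(e')-d(e')^*d(e)+c(e)^*d(e')^*+d(e)c(e')\ .
\end{equation}
Put $\nu(e)=\|c(e)\Psi\|+\|d(e)\Psi\|$. For any family with
$\int|e_\xi\rangle\langle e_\xi|\,d\xi\leq1$ we have
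$\int\nu(e_\xi)^2d\xi\leq2N_\Psi$. Let $P(B)$ be the part of $J(B)$ that
annihilates two excitations. The anticommutation relations give
\begin{equation}\label{pair}
\|P(B)\Psi\|\leq\|vB\|_\HS N_\Psi^{1/2}\ ,\qquad
\|P(B)^*\Psi\|\leq\|vB\|_\HS+\|P(B)\Psi\|\ .
\end{equation}

\begin{ex}\label{ex1}
The part of $J(B)$ that commutes with $\cN$ is bounded by $\|B\|\cN$. With
$S=S(\Gamma|\Gamma_A)$ we thus get
\[
|\Tr B(\gamma-\omega)|\leq C\|B\|S+C\big(\|vB\|_\HS+\|Bv\|_\HS\big)S^{1/2}\ .
\]
\end{ex}

\begin{ex}\label{ex2}
Let $\hh=L^2(\Lambda)$ for a torus $\Lambda$, and suppose that
$\omega(x,x)\leq\varrho$. Let $V\geq0$ be even and $W=\sum_{i<j}V(x_i-x_j)$. Then
\begin{equation}\label{pos}
\Tr\Gamma\wick W\geq-C\varrho\big(\|V\|_1S+\|V\|_2|\Lambda|^{1/2}S^{1/2}\big)\ .
\end{equation}
By monotone convergence it suffices to prove this for bounded $V$. Insert
$a_x=c_x+d_x^*$ into $\wick{a_x^*a_y^*a_ya_x}$, and note that
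$\|d_x\|^2\leq\varrho$. The term without any $d$ has expectation
$\|c_yc_x\Psi\|^2$. Those with one $d$ are bounded by
$\varrho^{1/2}\|c_yc_x\Psi\|(\nu_x+\nu_y)$, where $\nu_x=\nu(\delta_x)$, and are
absorbed by it at the cost of $C\varrho(\nu_x^2+\nu_y^2)$. All other terms that
contain both creation and annihilation operators are at most
$\varrho(\nu_x^2+\nu_y^2)$. There remain $\frac12\int dy\,P(V(\cdot-y))\,d_yc_y$
and its adjoint. By (\ref{pair}) their expectations are bounded by
$\varrho\int dy\,(\|V\|_2+(V*\nu)_y)\,\nu_y$. This proves (\ref{pos}) for $\Psi$,
with $N_\Psi$ in place of $S$, and Theorem~\ref{corr} applies to $-\wick W$.
\end{ex}

\section{Time Evolution of Jellium}\label{s3}

We consider spinless electrons on the torus $\Lambda=(\R/L\Z)^3$, $L\in\N$, with
the Hamiltonian
\begin{equation}
H_t=\dG\big(\tfrac12p^2+U_t\big)+\kappa W\ ,\qquad W=\sum_{i<j}V(x_i-x_j)\ ,
\end{equation}
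where $p=-i\hbar\nabla$ and $\kappa=(2\pi\hbar)^3$. The external potential $U_t$
is $\Z^3$-periodic and may vanish. The interaction is
\[
V(x)=\frac1{|\Lambda|}\sum_{k\in(2\pi/L)\Z^3}\hat V(k)e^{ikx}\ ,\qquad
\hat V(k)=\frac{4\pi}{k^2+\mu^2}\quad(k\neq0)\ .
\]
Any $\mu\geq0$ is allowed, and it may depend on $\hbar$. The uniform background
and the value of $\hat V(0)$ only add a function of $\hat n$ to $H_t$, and do not
affect the evolution of states. We fix $\hat V(0)=2\pi$. The state $\Gamma_t$
solves $i\hbar\partial_t\Gamma_t=[H_t,\Gamma_t]$. We assume that
$\Tr\Gamma_0(\dG(p^2)+\hat n^3)<\infty$.

This is ordinary jellium in rescaled units. The unit of length is
$(2\pi)^3\hbar$ Bohr radii. If the momenta are of order one, the physical density
is proportional to $\hbar^{-6}$, and the units of length and time are comparable
to the screening length and the inverse plasma frequency. The number $\hbar\mu$
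is proportional to the parameter $\mu/k_{\rm F}$ of \cite{HS}.

Let $\cB$ be the space of smooth functions $b(x,p)$ that are $\Z^3$-periodic in
$x$ and bounded with all derivatives. Let $\cS$ consist of those whose
derivatives all decrease rapidly in $p$. Weyl quantization is denoted by $\Op$.
We write $\rho[b]=\int b\,dp$ and
$\{b,b'\}=\nabla_pb\cdot\nabla_xb'-\nabla_xb\cdot\nabla_pb'$. Integrals of
symbols are over $[0,1]^3\times\R^3$. The Wigner function of the gas is
\[
\cW_t(b)=\frac\kappa{|\Lambda|}\Tr\Op(b)\gamma_t\ ,\qquad b\in\cB\ .
\]

Fix $\beta>0$ and a real $\alpha_0\in\cB$. Let $f_t$, $0\leq t\leq T$, solve the
Vlasov--Poisson equation
\begin{equation}\label{vp}
\partial_tf+\{h,f\}=0\ ,\qquad h=\tfrac12p^2+U+\Phi\ ,\qquad\Phi=V*\rho[f]\ ,
\end{equation}
with $f_0=(1+e^{\beta p^2/2+\alpha_0})^{-1}$. We assume that $U_t$ and $\Phi_t$
are $C^1$ in $t$ with values in the smooth periodic functions. (For $U=0$ and
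$\mu=0$, global regularity of (\ref{vp}) is classical, see \cite{BR,P}.) Then
\begin{equation}\label{zeta}
f_t=(1+e^{\beta h_t+\zeta_t})^{-1}\ ,\qquad
\partial_t\zeta+\{h,\zeta\}=-\beta\partial_t(U+\Phi)\ ,
\end{equation}
and integration along the characteristics shows that $\zeta_t$ is bounded in
$\cB$. Put $A_t=\Op(\beta h_t+\zeta_t)$. We measure the distance of a state from
$\Gamma_A$ by
\begin{equation}
\cE(\Gamma,A)=\frac1{|\Lambda|}\Big(S(\Gamma|\Gamma_A)
+\beta\kappa\Tr\Gamma\wick W\Big)\ .
\end{equation}
For comparison, the number of particles per volume is of order $\hbar^{-3}$.

The exchange potential of $f$ is $-\hbar^2\Sigma[f]$, where
\[
\Sigma[f](x,p)=4\pi\int\frac{f(x,p')\,dp'}{|p-p'|^2+\hbar^2\mu^2}\ .
\]
Let $f^{(1)}$ be the solution, with $f_0^{(1)}=0$, of
\begin{multline}\label{lin}
\partial_tf^{(1)}+\{h,f^{(1)}\}+\{V*\rho[f^{(1)}],f\}\\
=\{\Sigma[f],f\}-\frac1{24}\sum_{i,j,k}\partial_{x_i}\partial_{x_j}\partial_{x_k}
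(U+\Phi)\,\partial_{p_i}\partial_{p_j}\partial_{p_k}f\ .
\end{multline}
The equation dual to the left side is
\begin{equation}\label{dual}
\partial_sb+\{h,b\}+V*\rho[\{b,f\}]=0\ .
\end{equation}
Iteration along the characteristics solves (\ref{lin}) in $\cS$ and (\ref{dual})
in $\cB$.

\begin{thm}[{\bf Time Evolution of Jellium}]\label{jel}
There is a universal $\delta_0>0$ with the following property. Let
$0<\delta<\eps\leq\delta_0$, and suppose that
\begin{equation}\label{init}
\cE(\Gamma_0,A_0)\leq\hbar^{-1+\eps}\ .
\end{equation}
Then, for $\hbar$ small enough and $0\leq t\leq T$,
\begin{equation}\label{res1}
\frac{S(\Gamma_t|\Gamma_{A_t})}{|\Lambda|}\leq C\hbar^{-1+\delta}\ ,\qquad
\frac\kappa{|\Lambda|}\Tr\big|\gamma_t-\Op(f_t)\big|\leq C\hbar^{1+\delta/2}\ .
\end{equation}
Moreover, let $b\in\cB$ and let $b_s$ solve {\rm(\ref{dual})} with $b_t=b$. Then
\begin{equation}\label{res2}
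\cW_t(b)=\int b\,\big(f_t+\hbar^2f_t^{(1)}\big)
+\Big(\cW_0(b_0)-\int b_0f_0\Big)+O(\hbar^{2+\delta})\ .
\end{equation}
The constants and the threshold for $\hbar$ depend only on $T,\beta,\eps,\delta$
and on bounds for the derivatives of $\alpha_0$, $U$, $\Phi$ and $b$. They do not
depend on $L$ or $\mu$.
\end{thm}

In particular, one may let $L\to\infty$ at fixed density. The bracket in
(\ref{res2}) is the initial deviation from $f_0$, carried along by the linearized
equation. The first term on the right of (\ref{lin}) is the effect of exchange.
It would be absent in the Hartree approximation.

Condition (\ref{init}) holds trivially for $\Gamma_0=\Gamma_{A_0}$. We show after
the proof that it also holds for Gibbs states of the interacting gas in a
periodic potential. In both cases $\Gamma_t$ is $\Z^3$-invariant, so that
$\cW_t(b)$ is the expectation value in any single cell.

\section{Proof of Theorem~\ref{jel}}\label{s4}

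We write $\av X=|\Lambda|^{-1}\Tr\Gamma_tX$, and from now on $S$ is the relative
entropy \emph{per volume}. Distances are those of the torus, and $\hbar$ is
small. Fix a smooth radial $0\leq\theta\leq1$ with $\theta(p)=1$ for $|p|\leq1$
and $\theta(p)=0$ for $|p|\geq2$. We use two large parameters,
\[
R=\big(12\beta^{-1}\log(1/\hbar)\big)^{1/2}\ ,\qquad M=\hbar^{-\delta_0}\ .
\]
By $M^C$ we mean a constant times a power of $M$ with a universal exponent. Only
finitely many such factors occur, and $\delta_0$ is chosen so small that all of
them are less than $\hbar^{-1/4}$.

\subsection{The reference state}

We use the standard semiclassical calculus \cite[Chapters 7 and 8]{DS}. It holds
on $\Lambda$ uniformly in $L$, because $\Op(b)$ is the restriction of the
operator on $\R^3$ to periodic functions. Operators with symbols in $\cB$ are
bounded, and products and commutators have the Moyal expansion. For $b\in\cS$,
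the trace norm of $\Op(b)$ is at most $C\hbar^{-3}|\Lambda|$, and
$\kappa\Op(b)(x,x)=\rho[b](x)+O(\hbar^\infty)$ by Poisson summation. Error terms
for operators refer to their symbols, in $\cB$ unless stated otherwise.

Let $\sV[B]$ be the Hartree--Fock potential of $B$. It is multiplication by
$\kappa\int V(x-y)B(y,y)\,dy$, minus the operator with kernel
$\kappa V(x-y)B(x,y)$. For $B=\Op(b)$ the latter has the symbol
$\kappa|\Lambda|^{-1}\sum_k\hat V(k)b(x,p-\hbar k)$. The midpoint rule gives
\begin{equation}\label{hf}
\sV[\Op(b)]=V*\rho[b]-\hbar^2\Op(\Sigma[b])+O(\hbar^3)\ ,\qquad b\in\cS\ .
\end{equation}
Also, $\kappa\wick W=\kappa W-\dG(\sV[\omega])+\frac12\Tr\sV[\omega]\omega$.

It is convenient to replace $A_t$ by
\[
\tilde A_t=\beta h_t+O_t^\zeta\ ,\qquad O_t^\zeta=\Op\big(\theta(p/R)\zeta_t\big)\ ,
\]
where $h_t$ also denotes the Schr\"odinger operator. Unless we say otherwise,
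$\omega$, $S$, $\cE$ and Wick ordering now refer to $\tilde A_t$. By the
functional calculus, the symbol $w$ of $\omega$ has an expansion in $\cS$ in
powers of $\hbar$. There is no term of first order, and each term is bounded,
with its derivatives, by a polynomial times $e^{-\beta p^2/2}$. Since
$e^{-\beta R^2/4}=\hbar^3$, it follows that
\begin{equation}\label{sym}
w-f\ ,\quad\partial_t(w-f)\quad\text{and}\quad
\omega':=\dot\omega+\tfrac i\hbar[h,\omega]\qquad\text{are $O(\hbar^2)$ in $\cS$}\ .
\end{equation}
In particular $\omega(x,x)\leq C\hbar^{-3}$ and
\begin{equation}\label{resid}
\sr:=\sV[\omega]-\Phi=V*\rho[w-f]-\hbar^2\Op(\Sigma[f])+O(\hbar^3)=O(\hbar^2)\ .
\end{equation}
We call $e$ a \emph{tail symbol} if it is bounded in $\cB$ and vanishes for
$|p|\leq R$. Then $\Op(e)\omega=O(\hbar^3)$ in $\cS$. Example~\ref{ex1} yields
\begin{align}
|\av{J(B)}|&\leq C\|B\|\big(S+\hbar^{-3/2}S^{1/2}\big)&&\text{for all bounded $B$}\ ,
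\label{one}\\
|\av{J(B)}|&\leq C(S+1)&&\text{for $B=\Op(e)+O(\hbar^2)$}\ .\label{tail}
\end{align}

\subsection{The field energy}

Periodize $V_r$ in (\ref{dec}). For $r\leq1$ put $V_{<r}=\int_0^rV_{r'}dr'/r'$
and $V_{>r}=V-V_{<r}$. Then $V_{<r}\geq0$, $\|V_{<r}\|_1\leq2\pi r^2$ and
$\|V_{<r}\|_2\leq Cr^{1/2}$. Moreover $0\leq\hat V_{>r}(0)\leq2\pi$, and
\[
\hat V_{>r}(k)=\hat V(k)\,e^{-r^2(k^2+\mu^2)/2}\qquad(k\neq0)\ .
\]
Define the field energy of the fluctuations by
\[
\cF_r=\frac\kappa{|\Lambda|}\sum_k\hat V_{>r}(k)\,\av{J(e^{-ikx})J(e^{ikx})}\geq0\ .
\]

\begin{lem}\label{coer}
There are $r_0,C>0$ such that $\cE\geq\frac12S+\frac\beta2\cF_r-C/r$ for
$\hbar\leq r\leq r_0$. The same holds with $A_t$ in place of $\tilde A_t$.
\end{lem}

\begin{proof}
We have $|\Lambda|^{-1}\sum\hat V_{>r}(k)\leq C/r$. By (\ref{contr}) and
(\ref{one}), the contribution of $V_{>r}$ to $\kappa\av{\wick W}$ differs from
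$\frac12\cF_r$ by at most $Cr^{-1}(1+\kappa S)$. By (\ref{pos}), that of $V_{<r}$
is at least $-C(r^2S+r^{1/2}S^{1/2})$.
\end{proof}

We put $\cD=\cE+C_0$, with $C_0$ so large that $\cD\geq1+\frac12S$. Then
\begin{equation}\label{field}
\cF_r\leq C(\cD+1/r)\ ,\qquad\hbar\leq r\leq r_0\ .
\end{equation}
The quantities $\cD$ built from $A_t$ and from $\tilde A_t$ are comparable.
Indeed, if $A$ is one of the two operators and $A+B$ the other, then $B$ has a
tail symbol, and $\Delta=\omega_{A+B}-\omega_A$ is $O(\hbar^3)$ in $\cS$. Now
\[
S(\Gamma|\Gamma_{A+B})=S(\Gamma|\Gamma_A)+\Tr B(\gamma-\omega_A)
+S(\Gamma_A|\Gamma_{A+B})\ ,
\]
and the last term is at most $-\Tr B\Delta\leq C|\Lambda|$. The operator
$\kappa\wick W$ changes by $-J(\sV[\Delta])+\frac12\Tr\sV[\Delta]\Delta$. So
(\ref{tail}) gives $\cD_{A+B}\leq C\cD_A$.

\subsection{Localized observables}

Fix a normalized $g\in C_0^\infty(\R^3)$ supported in the unit ball. For
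$Z=(x,p)\in\Lambda\times\R^3$ let
$g_Z(y)=\hbar^{-3/2}g((y-x)/\hbar)e^{ip(y-x)/\hbar}$, and put
$dZ=\kappa^{-1}dx\,dp$. Then $\int|g_Z\rangle\langle g_Z|\,dZ=1$. We write
$B(Z,Z')=\langle g_Z,Bg_{Z'}\rangle$. A family $B_y$, $y\in\Lambda$, is
\emph{localized at scale} $r\in[\hbar,1]$ if for all $n$
\[
|B_y(Z,Z')|\leq C_n\chi_y(Z)\big(1+|x-x'|/\hbar+|p-p'|\big)^{-n}\ ,
\]
where $\chi_y(Z)=(1+|x-y|/r)^{-4}(1+|p|/R)^{-4}$. We let $\delta_y$ also denote
the form $|\delta_y\rangle\langle\delta_y|$.

\begin{lem}\label{loc}
If $B_y$ is localized at scale $r$, then
\begin{align}
\Big|\Big\langle\int dy\,Q(\delta_y\otimes B_y)\Big\rangle\Big|
&\leq CR^3\hbar^{-3}\big(r^3S+r^{3/2}S^{1/2}\big)\ ,\label{l1}\\
\Big\langle\int dy\,J(B_y)^*J(B_y)\Big\rangle
&\leq CR^3\hbar^{-3}r^3\big(1+r^3S\big)\ .\label{l2}
\end{align}
If $B_y$ is any trace class family, and $0\leq\vartheta_1,\vartheta_2\leq1$ are
functions of $p$ with $(\vartheta_i\omega\vartheta_i)(y,y)\leq\varrho$, then
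\begin{equation}\label{l3}
\Big|\Big\langle\int dy\,Q(\vartheta_1\delta_y\vartheta_2\otimes B_y)\Big\rangle\Big|
\leq C\sup_y\Tr|B_y|\,\big(S+\varrho^{1/2}S^{1/2}\big)\ .
\end{equation}
\end{lem}

\begin{proof}
Let $J_y=J(B_y)$, $e=\vartheta_1\delta_y$ and $e'=\vartheta_2\delta_y$. By
(\ref{four}), the integrand in (\ref{l3}) is
\[
c(e)^*J_yc(e')-d(e')^*J_yd(e)+c(e)^*d(e')^*J_y+J_yd(e)c(e')\ .
\]
The expectation of its integral in $\Psi$ is therefore at most
\begin{equation}\label{gen}
C\sup_y\|J_y\|\,N_\Psi+C(\varrho N_\Psi)^{1/2}
\Big(\int dy\,\big(\|J_y\Psi\|^2+\|J_y^*\Psi\|^2\big)\Big)^{1/2}\ .
\end{equation}
Since $\|J_y\|\leq2\Tr|B_y|$, Theorem~\ref{corr} gives (\ref{l3}).

Let $B_y$ be localized and $n_r=R^3r^3\hbar^{-3}$. Then
$\int\chi_y\,dZ\leq Cn_r$ and $\int\chi_y\,dy\leq Cr^3$. Expanding $B_y$ in the
$g_Z$ we get $\|J_y\|\leq Cn_r$ and $\|B_y\|_\HS^2\leq Cn_r$. By (\ref{four}) and
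(\ref{pair}),
\[
\|J_y\Psi\|+\|J_y^*\Psi\|\leq Cn_r^{1/2}+C\int\chi_y(Z)\,\nu(g_Z)\,dZ\ .
\]
Hence the integral in (\ref{gen}) is at most $Cn_r(|\Lambda|+r^3N_\Psi)$. This
gives (\ref{l1}), and also (\ref{l2}) for $\Psi$. To pass to $\Gamma_t$ in
(\ref{l2}), use (\ref{contr}) and apply Theorem~\ref{corr} to the two-body part.
The Schur test bounds $\int B_y^*B_y\,dy$ and $\int B_yB_y^*\,dy$ by $Cr^3$. So
the other terms in (\ref{contr}) contribute at most
$Cr^3(\hbar^{-3}|\Lambda|+N_\Psi)$ in $\Psi$, and $Cr^3(\hbar^{-3}+S)$ per volume
in $\Gamma_t$.
\end{proof}

We also need two-body operators that live on the scale $\hbar$. Write $G\in\cK$
if, for every $n$,
\begin{gather*}
|G(Z_1,Z_2;Z_3,Z_4)|\leq M^{C_n}\lambda^{-n}\ ,\\
\lambda=1+\sum_j|p_j|+\sum_{i<j}|x_i-x_j|/\hbar\ .
\end{gather*}
Only finitely many $n$ will be used.

\begin{lem}\label{micro}
If $G\in\cK$, then $\|G\|_\HS^2\leq M^C\hbar^{-3}|\Lambda|$ and
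\begin{align}
|\av{Q(G)}|&\leq C|\Lambda|^{-1/2}\|G\|_\HS\,S^{1/2}+M^CS\ ,\label{m1}\\
\hbar^{-1}\big|\av{[\kappa W-\dG(\Phi),Q(G)]}\big|
&\leq M^C\big(\hbar^{-2}+\hbar^{-3/2}\cD^{1/2}+\hbar\cD\big)\ .\label{m2}
\end{align}
\end{lem}

\begin{proof}
The first claim is clear. Expand $Q(G)$ in the operators $a(g_Z)$, and these in
$c$ and $d$. The integral of $|G|$ over any three of its arguments is at most
$M^C$. So a term that contains both creation and annihilation operators has
expectation at most $M^CN_\Psi$. The remaining terms are
$\int dZ\,T_Z\,c(g_Z)$ and the adjoint of such a term, where $T_Z$ is cubic in
annihilation operators. As in \cite{C}, we bound the expectation by
$N_\Psi^{1/2}(\int\|T_Z^*\Psi\|^2dZ)^{1/2}$ and normal order $T_ZT_Z^*$. The
fully contracted term integrates to at most $C\|G\|_\HS^2$. Each other term
contains creation and annihilation operators, and integrates to at most
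$M^CN_\Psi$. Theorem~\ref{corr} now gives (\ref{m1}).

For (\ref{m2}), undo the Wick ordering. It suffices to show the following for a
monomial $q$ in the $a(g_{Z_j})$ and $a^*(g_{Z_j})$, of degree at most four and
commuting with $\hat n$:
\begin{equation}\label{stab}
\hbar^{-1}\big|\Tr\Gamma_t[\kappa W-\dG(\Phi),q]\big|\leq\lambda^5\,\Xi(x_1)\ ,
\end{equation}
where the mean of $\Xi$ over $\Lambda$ is at most
$C(\hbar+\hbar^{3/2}\cD^{1/2}+\hbar^4\cD)$. The commutator replaces one factor
$a(g_{Z_j})$ of $q$ by
\[
-\int dy\,\overline{g_{Z_j}(y)}\,\big(\kappa\,\dG(V(\cdot-y))-\Phi(y)\big)a_y\ ,
\]
and acts correspondingly on the $a^*(g_{Z_j})$. The operator in brackets equals
\[
\varphi_{2\hbar}(y)+\kappa\,\dG(V_{<2\hbar}(\cdot-y))+O(\hbar^2)\ ,\qquad
\varphi_r(y)=\kappa J(V_{>r}(\cdot-y))\ ,
\]
where the error is a bounded function of $y$. It contributes $O(\hbar)$ to
(\ref{stab}).

The short range part replaces $a(g_{Z_j})$ by
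$-\kappa\int dz\,a_z^*a_z\,a(V_{<2\hbar}(\cdot-z)g_{Z_j})$. The last factor has
norm at most $C\hbar^{-1}\lambda^4\eta(z)$, with
$\eta(z)=(1+|z-x_1|/\hbar)^{-4}$. Move $a_z^*$ to the far left and $a_z$ to the
far right. Each contraction is $O(\hbar^{-3/2})$. The contribution to
(\ref{stab}) is thus at most
$C\lambda^4\hbar\int\eta(z)(\gamma_t(z,z)+\hbar^{-3})\,dz$. By (\ref{one}), its
mean over $x_1$ is at most $C\lambda^4(\hbar+\hbar^4S)$.

Up to a term independent of $y$, the operator $\varphi_{2\hbar}(y)$ is the
convolution of $\varphi_\hbar$ with a Gaussian of width $\sqrt3\,\hbar$ and mass
at most one. For $y$ in the support of $g_{Z_j}$, this gives
\begin{gather*}
\varphi_{2\hbar}(y)=\varphi_{2\hbar}(x_1)+\int dz\,\xi(y,z)\cdot\nabla\varphi_\hbar(z)\ ,\\
|\xi(y,z)|\leq C\lambda^5\hbar^{-2}\eta(z)\ .
\end{gather*}
Move $\varphi_{2\hbar}(x_1)$ and $\nabla\varphi_\hbar(z)$ to the far left. Their
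commutators with $a(e)$ or $a^*(e)$ have norm at most $C\hbar^2\|e\|$ and
$C\hbar\|e\|$, respectively, and contribute $C\lambda^5\hbar$ to (\ref{stab}).
The terms $\varphi_{2\hbar}(x_1)q$ cancel, since $q$ has as many creation as
annihilation operators. What is left is at most
\[
C\lambda^5\hbar^{-3}\int dz\,\eta(z)\big(\Tr\Gamma_t|\nabla\varphi_\hbar(z)|^2\big)^{1/2}\ .
\]
Because $k^2\hat V_{>\hbar}\leq4\pi$, the mean of this over $x_1$ is at most
$C\lambda^5(\kappa\cF_\hbar)^{1/2}$. Now use (\ref{field}).
\end{proof}

\subsection{The correlation term}

Let $O_t=\Op(o_t)$, where $o_t$ is supported in $|p|\leq2R$, and $o_t$ and
$R^{-1}\partial_to_t$ are bounded in $\cB$. Wick ordering the commutator of $W$
and $\dG(O)$ gives
\begin{multline}\label{eom}
\frac d{dt}\av{\dG(O)}=\Big\langle\dG\big(\dot O+\tfrac i\hbar[h+\sr,O]\big)\Big\rangle\\
+\Big\langle J\big(\sV\big[\tfrac i\hbar[O,\omega]\big]\big)\Big\rangle+\av{Q_O}\ ,
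\end{multline}
where
\[
Q_O=\frac{i\kappa}\hbar\int dy\,Q\big(\delta_y\otimes[V(\cdot-y),O]\big)\ .
\]
This last term is the one that Hartree--Fock theory neglects.

\begin{lem}\label{main}
There is a $C^1$ function $\sigma(t)$ with $|\sigma|\leq C\hbar^{1/4}\cD$ and
\[
\big|\av{Q_O}+\dot\sigma\big|\leq CR^{3/2}\cD+CR^{11}(M\hbar)^{-1}\ .
\]
\end{lem}

\begin{proof}
Let $r_1=R^{-3}$. We split
\[
V=V_{>r_1}+\int_{M\hbar}^{r_1}\frac{dr}r\,V_r+V_{\rm uv}+V_{\rm mid}\ ,
\]
where $\hat V_{\rm mid}(k)=\hat V_{<M\hbar}(k)\,\theta(\hbar k/M)$, and
$V_{\rm uv}$ is the rest of $V_{<M\hbar}$. By (\ref{dec}),
$|\partial^\alpha\hat V_{<r}(k)|\leq C_\alpha(|k|+1/r)^{-2-|\alpha|}$, uniformly
in $\mu$. We estimate the four contributions to $\av{Q_O}$ in turn.

\smallskip\noindent\emph{Long range.}
We have $\frac i\hbar[e^{ikx},O]=k\cdot D_k$, where $D_k$ is bounded, with symbol
$-ie^{ikx}\int_{-1/2}^{1/2}\nabla_po(x,p+s\hbar k)\,ds$. The contribution is
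\[
\frac\kappa{|\Lambda|}\sum_k\hat V_{>r_1}(k)\,\av{Q(e^{-ikx}\otimes k\cdot D_k)}\ .
\]
By (\ref{contr}), (\ref{one}) and the Schwarz inequality, it is bounded by
\[
C\cF_{r_1}^{1/2}\Big(\frac\kappa{|\Lambda|}\sum_ke^{-r_1^2k^2/2}
\av{J(D_k)^*\cdot J(D_k)}\Big)^{1/2}+Cr_1^{-2}(1+\kappa S)\ .
\]
Put $B_y=r_1^3|\Lambda|^{-1}\sum_ke^{-r_1^2k^2/4}e^{-iky}D_k$. Up to a constant,
the kernel of $B_y$ is the periodization of the kernel of $\Op(\nabla_po)$ times
$\int_0^1e^{-|sx+(1-s)x'-y|^2/r_1^2}ds$. Integration by parts shows that $B_y$ is
localized at scale $r_1$. By Parseval's identity and (\ref{l2}), the expression
in brackets is at most $CR^3(S+r_1^{-3})$. With (\ref{field}) we get the bound
$CR^{3/2}(\cD+r_1^{-3})$.

\smallskip\noindent\emph{Intermediate range.}
Similarly, $r^2\hbar^{-1}[V_r(\cdot-y),O]$ has the kernel of $\Op(\nabla_po)$
times $r^2\int_0^1\nabla V_r(sx+(1-s)x'-y)\,ds$, up to a constant. It is
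localized at scale $r$. By (\ref{l1}), the contribution is at most
\[
CR^3\int_{M\hbar}^{r_1}\frac{dr}r\big(rS+r^{-1/2}S^{1/2}\big)
\leq CS+CR^6(M\hbar)^{-1}\ .
\]

\smallskip\noindent\emph{The singularity.}
We have $|V_{\rm uv}(x)|\leq C_n|x|^{-1}(1+M|x|/\hbar)^{-n}$. Hence
\[
\|V_{\rm uv}(\cdot-y)g_Z\|\leq C\hbar^{-1}M^{-1/2}(1+|x-y|/\hbar)^{-4}\ .
\]
Expanding $O$ in the $g_Z$ we obtain
$\Tr|[V_{\rm uv}(\cdot-y),O]|\leq CR^3\hbar^{-1}M^{-1/2}$. By (\ref{l3}), the
contribution is at most
\[
CR^3M^{-1/2}\big(\hbar S+\hbar^{-1/2}S^{1/2}\big)\leq CS+CR^6(M\hbar)^{-1}\ .
\]

\smallskip\noindent\emph{The Fermi wavelength.}
For $V_{\rm mid}$ these estimates would give a term of order $\hbar^{-1}$, which
is as large as the exchange effect. We gain by averaging in time. Let
$\vartheta=\theta(p/4M)$, and write
$\delta_y=\delta_y\vartheta+\delta_y(1-\vartheta)$. Since $V_{\rm mid}$ transfers
momentum at most $2M$, the second term may be replaced by
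$(1-\theta(p/M))\delta_y(1-\vartheta)$. For it we use (\ref{l3}), where the trace
norm is at most $\hbar M^C$, and $\varrho\leq C_n\hbar^{-3}M^{-n}$ for every $n$.
This gives $CS+C(M\hbar)^{-1}$. It remains to treat $\av{Q(G)}$, where
\[
G=\frac{i\kappa}\hbar\,[V_{\rm mid}(x_1-x_2),O_1]\,\vartheta(p_2)\ .
\]
Let $\tau=M^5\hbar$, $h^0=\frac12(p_1^2+p_2^2)$ and
$G(s)=e^{ish^0/\hbar}Ge^{-ish^0/\hbar}$. Define
\[
\bar G=\frac1\tau\int_0^\tau G(s)\,ds\ ,\qquad
K=\int_0^\tau\Big(1-\frac s\tau\Big)G(s)\,ds\ ,
\]
so that $\frac i\hbar[h^0,K]=\bar G-G$. In the variables $x_j/\hbar$, the symbols
of $G/\hbar$ and $\dot G/\hbar$ are smooth and decrease rapidly in $p_1$, $p_2$
and $(x_1-x_2)/\hbar$, with seminorms bounded by powers of $M$. The free
evolution for a time $s\leq\tau$ preserves these properties. So does taking the
commutator with $(U+\Phi)(x_j)/\hbar$, whose derivatives are bounded in these
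variables. Thus $\bar G\in\hbar\cK$, while $K$ and
\[
K'=\dot K+\tfrac i\hbar\big[(U+\Phi)(x_1)+(U+\Phi)(x_2),K\big]
\]
lie in $\hbar^2\cK$. Put $\sigma=\av{Q(K)}$. By (\ref{m1}), both $|\sigma|$ and
$|\av{Q(K')}|$ are at most
$M^C(\hbar^{1/2}S^{1/2}+\hbar^2S)\leq C\hbar^{1/4}\cD$. Differentiating, and
recalling that the Wick ordering depends on $t$, we get
\begin{multline*}
\av{Q(G)}+\dot\sigma=\av{Q(\bar G)}+\av{Q(K')}-\av{J(K\cdot\omega')}\\
+\tfrac i\hbar\av{[\kappa W-\dG(\Phi),Q(K)]}\ .
\end{multline*}
Here $K\cdot\omega'$ is the signed sum of the four single contractions of $K$
with $\omega'$. Its norm is at most $M^C\hbar^4$ by (\ref{sym}). So (\ref{one})
and (\ref{m2}) bound the last two terms by
$M^C(1+\hbar^{1/2}\cD^{1/2}+\hbar^3\cD)\leq C\cD+\hbar^{-1/4}$.

Finally we estimate $\|\bar G\|_\HS$. Let $\hat o(q,p)$, $q\in2\pi\Z^3$, be the
Fourier coefficients of $o$ in $x$. The operator $G$ sends the momenta
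$(p_1,p_2)$ to $(p_1+\hbar k+\hbar q,\,p_2-\hbar k)$, $k\neq0$, with amplitude
\[
\frac{i\kappa\hat V_{\rm mid}(k)}{\hbar|\Lambda|}
\Big(\hat o\big(q,p_1+\tfrac\hbar2q\big)
-\hat o\big(q,p_1+\hbar k+\tfrac\hbar2q\big)\Big)\vartheta(p_2)\ .
\]
The change $E$ of the kinetic energy is $-\hbar k\cdot p_2$ plus a term
independent of $p_2$. The time average multiplies the amplitude by a factor of
modulus at most $\min\{1,2\hbar/(\tau|E|)\}$. Sum its square over
$|p_2|\leq8M$, first along the coordinate axis in which $k$ has its largest
component. The result is at most
$CM^2|\Lambda|\hbar^{-3}(\hbar+(\tau|k|)^{-1})$. The sum of $|\hat o|^2$ over $q$
and $p_1$ is at most $CR^3|\Lambda|\hbar^{-3}$. Therefore
\[
\frac{\|\bar G\|_\HS^2}{|\Lambda|}\leq\frac{CR^3M^2}{\hbar^2|\Lambda|}
\sum_{k\neq0}\frac{\hbar+(\tau|k|)^{-1}}{(|k|+(M\hbar)^{-1})^4}
\leq CR^3\Big(M^3+\frac{M^4}\tau\Big)\ .
\]
Since $M^4/\tau=(M\hbar)^{-1}$, (\ref{m1}) gives
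$|\av{Q(\bar G)}|\leq CS+CR^3(M\hbar)^{-1}$.
\end{proof}

\subsection{Conclusion}

We first prove (\ref{res1}). Let $O=O^\zeta$ and $\cD'=\cD+\beta\av{J(\sr)}$. By
(\ref{resid}) and (\ref{one}), $|\cD'-\cD|\leq C\hbar^{1/2}\cD$. By definition,
\begin{multline*}
|\Lambda|(\cD'-C_0)=\Tr\Gamma_t\log\Gamma_t+\beta\Tr\Gamma_tH_t+\Tr O\gamma_t\\
+\log Z+\tfrac\beta2\Tr\sV[\omega]\omega-\beta\Tr\sr\,\omega\ .
\end{multline*}
The first term is constant, and the second has derivative
$\beta\Tr\dot U\gamma_t$. Put
\[
F=\partial_t\tilde A+\tfrac i\hbar[h,\tilde A]
=\beta(\dot U+\dot\Phi)+\dot O+\tfrac i\hbar[h,O]\ .
\]
Then $\partial_t\log Z=-\Tr F\omega$. By (\ref{zeta}), $F=\Op(e)+O(\hbar^2)$ with
a tail symbol $e$. Since $\omega$ commutes with $\beta h+O$, we have
$\frac i\hbar[O,\omega]=\beta(\dot\omega-\omega')$. With (\ref{eom}) we arrive at
\begin{multline*}
\dot\cD'=\av{Q_O}+\Big\langle J\Big(F+\tfrac i\hbar[\sr,O]
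+\beta\sV[\dot\omega-\omega']-\beta\dot\Phi\Big)\Big\rangle\\
-\beta|\Lambda|^{-1}\Tr\sr\,\omega'\ .
\end{multline*}
By (\ref{hf}) and (\ref{sym}), $\sV[\dot\omega-\omega']=\dot\Phi+O(\hbar^2)$. So
the second term is at most $C\cD$ by (\ref{tail}), and the third is $O(\hbar)$.
Lemma~\ref{main} shows that $\cD'+\sigma$ is comparable to $\cD$, and that
\[
\frac d{dt}(\cD'+\sigma)\leq CR^{3/2}(\cD'+\sigma)+CR^{11}\hbar^{-1+\delta_0}\ .
\]
Now $R^{3/2}=o(\log(1/\hbar))$, so $e^{CR^{3/2}}$ grows more slowly than any
power of $1/\hbar$. Gronwall's lemma and (\ref{init}) give
\begin{equation}\label{dbound}
\sup_{0\leq t\leq T}\cD\leq C_{\delta'}\hbar^{-1+\delta'}\qquad
\text{for every $\delta'<\eps$}\ .
\end{equation}
The same then holds for $A_t$, which is the first bound in (\ref{res1}). The
second follows from (\ref{one}) by duality, and from (\ref{sym}).

To prove (\ref{res2}), let $O_s=\Op(\theta(p/R)b_s)$ and
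$\psi=V*\rho[\{b,f\}]$. Write $\nabla^3\!:\!\nabla_p^3$ for the triple sum in
(\ref{lin}). By (\ref{dual}) and the Moyal expansion,
\[
\dot O+\tfrac i\hbar[h,O]=-\psi
+\tfrac{\hbar^2}{24}\Op\big(\nabla^3(U+\Phi)\!:\!\nabla_p^3b\big)+\Op(e)+O(\hbar^4)\ ,
\]
with a tail symbol $e$. Also $\sV[\frac i\hbar[O,\omega]]=\psi+O(\hbar^2)$.
Insert this in (\ref{eom}) and write $\dG(B)=J(B)+\Tr B\omega$. The two terms
containing $J(\psi)$ cancel, and the other one-body terms are $O(\cD)$ by
(\ref{tail}). Since $\kappa\cD\geq\kappa$, we obtain
\begin{multline*}
\kappa\frac d{ds}\av{\dG(O)}=-\int\psi w+\int\sr\,\{b,f\}
+\frac{\hbar^2}{24}\int f\,\nabla^3(U+\Phi)\!:\!\nabla_p^3b\\
+\kappa\av{Q_O}+O(\kappa\cD)\ ,
\end{multline*}
where $\sr$ is identified with its symbol. By (\ref{resid}),
\[
\int\sr\,\{b,f\}=\int\psi\,(w-f)+\hbar^2\int b\,\{\Sigma[f],f\}+O(\hbar^3)\ .
\]
Thus $w-f$ drops out. Furthermore $-\int\psi f=\frac d{ds}\int bf$. The terms of
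order $\hbar^2$ are the pairing of $b$ with the right side of (\ref{lin}), which
equals $\frac d{ds}\int bf^{(1)}$. Hence
\[
\frac d{ds}\Big(\kappa\av{\dG(O)}-\int b\,\big(f+\hbar^2f^{(1)}\big)\Big)
=\kappa\av{Q_O}+O(\kappa\cD)\ .
\]
Integrate from $0$ to $t$. By Lemma~\ref{main} and (\ref{dbound}) with
$\delta<\delta'<\eps$, the right side gives $O(\hbar^{2+\delta})$. At the two
endpoints, $\kappa\av{\dG(O_s)}=\cW_s(b_s)+O(\kappa\cD)$, because
$(1-\theta(p/R))b_s$ is a tail symbol. This proves (\ref{res2}). \qed

\begin{ex}
Let $\alpha_0=\alpha_0(x)$ be smooth and periodic, and put
$U'=\alpha_0/\beta-\Phi_0$. Then $f_0$ is the Thomas--Fermi equilibrium at
inverse temperature $\beta$ in the potential $U'$, which includes the chemical
potential. Take for $\Gamma_0$ the exact Gibbs state, proportional to
\[
\exp\big(-\beta\,\dG(\tfrac12p^2+U')-\beta\kappa W\big)\ .
\]
It has the required moments, since $W\geq-C\hat n$. Let Wick ordering and
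$\sr=\sV[\omega]-\Phi_0=O(\hbar^2)$ refer to $A_0$. Up to a constant, the
exponent is $-\dG(A_0)-\beta\kappa\wick W-\beta J(\sr)$. By the Gibbs variational
principle, $\Gamma_0$ minimizes $\cE+\beta\av{J(\sr)}$, and this functional
vanishes at $\Gamma_{A_0}$. So (\ref{one}) and Lemma~\ref{coer} give
$\cE\leq C\hbar^{1/2}(\cE+C_0)$, and (\ref{init}) holds.

Theorem~\ref{jel} therefore describes the nonlinear response of the gas when $U'$
is replaced by $U_t$. The exchange term in (\ref{lin}) does not vanish unless
$\alpha_0$ is constant. Indeed, for large $p$ it behaves at $t=0$ like
$4\pi\beta|p|^{-2}\,p\cdot\nabla\rho[f_0]\,f_0$.
\end{ex}

\begin{rem}
We have not tried to optimize $\delta_0$. Collisions are expected to enter
(\ref{res2}) at the order $\hbar^3\log(1/\hbar)$, and our estimates do not reach
this order. The constants also depend on $\beta$, so the evolution of the ground
state is not covered.
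\end{rem}

\end{document}
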